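# Sen Operators and Ramification of $p$-adic Analytic Extensions of Arbitrary Valuation Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over discretely valued fields, theorems of Sen, Ohkubo and He recover the Lie algebra of inertia of a $p$-adic Galois representation from its Sen operators. We construct Sen operators over an arbitrary complete valuation field extension of $\mathbb Q_p$ of height $1$, and extend these theorems to that generality. We also prove that the Sen operators give the growth rate of the different, form the exact annihilator of the locally analytic vectors, and detect perfectoidness. It follows that the geometric Sen operators of a smooth rigid space determine the Lie algebras of its geometric inertia groups, and that the geometric Sen morphism of a perfectoid torsor is generically surjective, as conjectured by Qiu and Yu.

## 1. Introduction

**1.1.** Let $\mathfrak g$ be a finite-dimensional $\mathbb Q_p$-space and $A$ a $\mathbb Q_p$-algebra. The *rational hull* of a subset $\Phi\subseteq A\otimes\mathfrak g$ is the smallest $\mathbb Q_p$-subspace $S\subseteq\mathfrak g$ with $\Phi\subseteq A\otimes S$. Sen [Se3, Theorem 11] proved that the rational hull of the Sen operator of a $p$-adic Galois representation is the Lie algebra of the image of inertia, for a complete discrete valuation field with perfect residue field. Ohkubo [Oh] allowed a residue field with a finite $p$-basis, using the operators of Brinon [Br]. He [He1, 1.5, 1.8] made these operators canonical and extended the theorem to $p$-adic varieties.

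These results concern arithmetic inertia, and rest on the ramification theory of discrete valuations. He asks whether the geometric Sen operators determine a geometric inertia group in the same way [He1, 5.44]. Recently Qiu and Yu [QY, §1.3] adapted Sen's argument to the type $2$ points of a curve over $\mathbb C_p$, where they show that a representation admitting a period matrix has finite inertia. Here we remove all hypotheses on the value group and the residue field, and prove a quantitative statement.

**1.2.** Let $K$ be a complete valuation field extension of $\mathbb Q_p$ of height $1$, with $v(p)=1$. Let $\mathbf C$ be the completion of an algebraic closure $\overline K$. We need three objects.

- The *Faltings extension* is the $\mathbf C$-vector space $\mathscr E_K=\varprojlim_{x\mapsto px}\Omega^1_{\mathcal O_{\overline K}/\mathcal O_K}$. Its dimension may be infinite.
- The *depth*, or logarithmic different, of a finite extension $E/F$ is $\delta(E/F)=\inf_{x\in E^\times}\big(v(\mathrm{Tr}_{E/F}x)-v(x)\big)$.
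- The *wild group* $P_K\subseteq G_K$ consists of those $\sigma$ with $\inf_{x\in E^\times}v(\sigma x/x-1)>0$ for every finite Galois extension $E/K$.

If $K$ is defectless, for instance discretely valued, then $P_K$ is the wild inertia group (cf. 6.2).

**Theorem 1.3** (cf. 4.6, 5.4, 6.3, 6.4, 7.3). *Let $L/K$ be a Galois extension whose group $\mathcal G$ is $p$-adic analytic, with Lie algebra $\mathfrak g$. There is a canonical $G_K$-equivariant $\mathbf C$-linear map*
$$\theta:\mathbf C\otimes_{\mathbb Q_p}\mathfrak g^*\longrightarrow\mathscr E_K(-1),$$
*functorial in $K$ and $\mathcal G$. Let $\Phi=(\ker\theta)^\perp\subseteq\mathbf C\otimes\mathfrak g$ be the space of Sen operators, and let $r=\dim\Phi$.*

1. *The rational hull of $\Phi$ is the Lie algebra of the image of $P_K$ in $\mathcal G$. If $K$ is defectless, this is the Lie algebra of the inertia subgroup of $\mathcal G$.*
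2. *Let $L_n$ be the fixed field of $\mathcal G_0^{p^n}$, for an open normal uniform subgroup $\mathcal G_0\subseteq\mathcal G$. Then $\delta(L_n/K)=rn+O(1)$.*
3. *The space $\Phi$ is the annihilator in $\mathbf C\otimes\mathfrak g$ of the locally analytic vectors of $\widehat L$.*
4. *The field $\widehat L$ is perfectoid if and only if $\theta$ is surjective.*

If $K$ is discretely valued and its residue field has a finite $p$-basis, then $\theta$ is the transpose of He's Sen action (cf. 8.2), and (1) is the theorem of Sen and Ohkubo. For local fields, (2) and (4) follow from Sen's work [Se1, Se3], and (3) is due to Berger and Colmez [BC]. At points of algebraic varieties, the "if" part of (4) corresponds to He's perfectoidness criterion [He2].

Our first application treats two questions raised in [He1, 5.44, 12.23]. For a complete discrete valuation field $K$ with residue field $\kappa$, let $K_{\rm can}$ be the algebraic closure of $W(\bigcap_n\kappa^{p^n})[1/p]$ in $K$. Let $I^{\rm geo}_K$ be the inertia subgroup of $\mathrm{Gal}(\overline K/K\overline{K}_{\rm can})$.

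**Theorem 1.4** (cf. 8.3).

1. *Let $K$ be discretely valued with a finite residual $p$-basis, and let $(V,\rho)$ be a finite-dimensional $\mathbb Q_p$-representation of $G_K$. Then the rational hull of the geometric Sen operators $\Phi^{\rm geo}(\mathbf C\otimes V)$ is $\mathrm{Lie}(\rho(I_K^{\rm geo}))$.*
2. *Let $B$ be a quasi-adequate algebra in the sense of* [He1], *for instance one with a semi-stable chart, and keep the notation of* [He1, 11.17, 11.18]. *Then the rational hull of $\Phi^{\rm geo}(W)$ is $\sum_{\mathfrak q}\mathrm{Lie}(\rho(I_{\mathfrak q}^{\rm geo}))$, where $I_{\mathfrak q}^{\rm geo}$ is the image of $I^{\rm geo}_{E_{\mathfrak p}}$.*
3. *In the situation of* [He1, 12.22], *the whole module $\Phi_{\mathcal G}$ of Sen operators annihilates the $\mathcal G$-locally analytic vectors of $\widehat{\overline B}[1/p]$.*

The question in [He1, 5.44] is posed with $K(\mu_{p^\infty})$ in place of $K\overline K_{\rm can}$. In that form the answer is negative. Indeed, $\Phi^{\rm geo}=0$ for $K=\mathbb Q_p$, whereas $\mathbb Q_p(\mu_{p^\infty},p^{1/p^\infty})/\mathbb Q_p(\mu_{p^\infty})$ has infinite inertia. For the geometric operators, (3) is due to Pan [Pa], He [He1] and Rodríguez Camargo [RC]. A stack-theoretic treatment of arithmetic and geometric operators together is given in [ALRS, §6.4].

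**1.5.** Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$, and $X$ a connected smooth rigid space over $C$. Let $\widetilde X\to X$ be a pro-étale torsor under a compact $p$-adic analytic group $\mathcal G$. Its *geometric Sen morphism* [RC, 3.3.4] is a map
$$\theta_{\widetilde X}:\widehat{\mathcal O}_X\otimes\mathfrak g^*\longrightarrow\widehat{\mathcal O}_X\otimes\Omega^1_X(-1),$$
where $\mathfrak g^*$ denotes the coadjoint local system.

Let $x\in X$ be a point of rank $1$, and $\tilde x$ a geometric point of $\widetilde X$ above it. We obtain a homomorphism $\rho_{\tilde x}:G_{\mathcal H(x)}\to\mathcal G$. Let $I_{\tilde x}$ be the image of inertia, and let $\Phi^{\rm geo}_{\tilde x}$ be the image of the transpose of the fibre of $\theta_{\widetilde X}$ at $\tilde x$.

The point $x$ is *Abhyankar* if the residual transcendence degree and the rational rank of $\mathcal H(x)/C$ add up to $\dim X$. The generic points of the special fibre of a formal model give examples.

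**Theorem 1.6** (cf. 8.4). *Let $x$ be an Abhyankar point of $X$.*

1. *The rational hull of $\Phi^{\rm geo}_{\tilde x}$ is $\mathrm{Lie}(I_{\tilde x})$.*
2. *The space $\sum_{g\in\mathcal G}\mathrm{Ad}(g)\mathrm{Lie}(I_{\tilde x})$ is the sum of the rational hulls of all the $\Phi^{\rm geo}_{\tilde y}$, so it does not depend on $x$. In particular, $\theta_{\widetilde X}=0$ if and only if $I_{\tilde x}$ is finite.*
3. *The completed residue field of $\widetilde X$ at a point above $x$ is perfectoid if and only if $\theta_{\widetilde X}$ is surjective over a dense Zariski open subset of $X$.*

**Corollary 1.7** (cf. 8.5).

1. *If $\widetilde X$ is perfectoid in the sense of* [Sc, 4.3], *then $\theta_{\widetilde X}$ is surjective over a dense Zariski open subset of $X$.*
2. *Let $k$ be a complete discrete valuation field extension of $\mathbb Q_p$ with perfect residue field, and $\mathcal X$ a proper smooth $\mathcal O_k$-scheme with geometrically connected fibres. A $\mathbb Q_p$-representation of $\pi_1(\mathcal X_{\overline k})$ with torsion-free image has zero geometric Sen operator if and only if it factors through the fundamental group of the geometric special fibre.*

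Part (1) proves [QY, Conjecture 1.2], which Qiu and Yu established for curves. They also show that surjectivity can fail at some points.

**1.8.** Following Sen [Se1, Se2], we use the large abelian quotients $\mathcal G_0^{p^n}/\mathcal G_0^{p^{2n}}$. Upper ramification groups are replaced by one inequality for cyclic extensions of degree $p^2$, proved in Section 3. It is a variant of Hyodo's inequality [Hy] for discrete valuations.

In Section 4 we define $\theta$ as a limit of logarithmic differentials of Kummer generators of these quotients. The use of differentials and normalized traces goes back to Tate [Ta] and Fontaine [Fo], and was developed for general valuations in [He2, He3].

In Section 5 we bound the depth from below by the image of $\theta$, and from above by its kernel. Section 6 treats the wild group and perfectoidness. Section 7 constructs analytic vectors as functions on a homogeneous space, in the spirit of [BC]. The applications are in Section 8.

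## 2. Notation and Conventions

**2.1.** We keep the notation of 1.2 and put $\mathcal O=\mathcal O_{\overline K}$. The letters $E,F$ denote subextensions of $\overline K/K$. We fix a compatible system $\zeta=(\zeta_{p^n})$ of primitive roots of unity, and write $\chi$ for the cyclotomic character. For real $a$, the congruence $x\equiv y\bmod p^a$ means $v(x-y)\ge a$. The letter $c$ denotes a non-negative integer independent of $n$, which may increase from one occurrence to the next.

We use Ax's theorem [Ax] in the following form. *If $x\in\mathbf C$ and $gx\equiv x\bmod p^a$ for all $g\in G_F$, then $x$ is congruent modulo $p^{a-2}$ to an element of $F$.* In particular $\mathbf C^{G_F}=\widehat F$.

**2.2.** Let $\mathcal G$ be a compact $p$-adic analytic group of dimension $d$ (see [DDMS]). Choose an open normal uniform subgroup $\mathcal G_0=\exp(\Lambda)$, where $\Lambda\subseteq\mathfrak g$, and put $\mathcal G_n=\exp(p^n\Lambda)$. The logarithm induces a group isomorphism $\mathcal G_n/\mathcal G_{2n}\cong p^n\Lambda/p^{2n}\Lambda$, and $\mathcal G_n$ acts trivially on $\Lambda/p^n\Lambda$. An $\mathrm{Ad}(\mathcal G)$-stable subspace $S\subseteq\mathfrak g$ is the Lie algebra of the closed normal subgroup $N_S=\exp(S\cap\Lambda)$.

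For a continuous homomorphism $\rho:G_K\to\mathcal G$, let $L$ and $L_n$ be the fixed fields of $\ker\rho$ and $\rho^{-1}(\mathcal G_n)$. Changing $\mathcal G_0$, or replacing $\mathcal G$ by the image of $\rho$, gives a tower $(L_n')$ with $L_n\subseteq L'_{n+c}$ and $L'_n\subseteq L_{n+c}$. For $\lambda\in\mathbf C\otimes\mathfrak g^*$ and $g\in G_{L_0}$, we abbreviate $\lambda(\log\rho(g))$ to $\lambda(g)$.

**2.3.** The depth has the following properties.

- (a) $0\le\delta(E/F)\le v([E:F])$. For every $\varepsilon>0$ there is $w\in E$ of trace $1$ with $v(w)\ge-\delta(E/F)-\varepsilon$.
- (b) It is additive in towers $E'/E/F$. Indeed, an element nearly realizing $\delta(E'/E)$ can be rescaled by $E^\times$ so that its trace nearly realizes $\delta(E/F)$.
- (c) If $E/F$ is Galois, then $\delta(EF'/F')\le\delta(E/F)$ for every $F'/F$. Indeed, $\mathrm{Tr}_{EF'/F'}$ extends $\mathrm{Tr}_{E/E\cap F'}$.

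## 3. Depth of Cyclic Extensions

In this section $F$ contains $\mu_p$.

**Lemma 3.1.** *Let $E/F$ be cyclic of degree $p$, with generator $\sigma$ and depth $\delta$. Put*
$$i=\inf_{x\in E^\times}v(\sigma x/x-1),\qquad s=\sup\{v(y-1)\mid y\in E,\ \sigma y=\zeta_py\}.$$
*Then $\delta=(p-1)i$ and $s=(1-\delta)/(p-1)$.*

*Proof.* A Kummer generator shows that $i\le\frac1{p-1}$. Hence each $\sigma-\zeta_p^j$ raises valuations by at least $i$. As $\mathrm{Tr}=\prod_{j=1}^{p-1}(\sigma-\zeta_p^j)$, we get $\delta\ge(p-1)i$. Conversely, let $x\notin F$ have minimal polynomial $f$. All the $\sigma^jx-x$ with $0<j<p$ have the same valuation. So $x^{p-1}/f'(x)$ has valuation $-(p-1)v(\sigma x/x-1)$, and it has trace $1$ by Euler's formula. Thus $\delta\le(p-1)i$.

Suppose that $\sigma y=\zeta_py$ and $v(y-1)>0$. Taking $x=y-1$ gives $v(y-1)\le\frac1{p-1}-i$. Conversely, let $\mathrm{Tr}(w)=1$ and put $y=\prod_{j\ne1}(\sigma-\zeta_p^j)w$, where $0\le j<p$. Then $\sigma y=\zeta_py$ and
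$$y-1=(\zeta_p-1)\prod_{j=2}^{p-1}(\sigma-\zeta_p^j)w.$$
Letting $v(w)$ tend to $-(p-1)i$, we obtain $s\ge\frac1{p-1}-i$. ∎

**Lemma 3.2.** *Let $E_2/F$ be cyclic of degree $p^2$, with intermediate field $E_1$. Put $\delta_1=\delta(E_1/F)$ and $\delta_2=\delta(E_2/E_1)$. Then*
$$\delta_2\ge\min\{\tfrac32\delta_1,\ \tfrac12(1+\delta_1)\}.$$

*Proof.* Let $\sigma$ generate $\mathrm{Gal}(E_2/F)$, and let $s_1,s_2$ be the invariants of 3.1 for the two layers. Take $y\in E_2$ with $\sigma^py=\zeta_py$ and $t=v(y-1)\ge0$. The element $y'=\prod_{j=0}^{p-1}\sigma^jy$ satisfies $\sigma y'=\zeta_py'$, so it lies in $E_1$.

The element $z=y^p-1\in E_1$ is a norm of $y-1$ up to sign, so $v(z)=pt$. Likewise $v(y'^p-1)=p\,v(y'-1)$. Expanding the norm gives
$$y'^p=\mathrm N_{E_1/F}(1+z)=1+\mathrm N_{E_1/F}(z)+\mathrm{Tr}_{E_1/F}(z')$$
for some $z'\in E_1$ with $v(z')\ge v(z)$. Hence $s_1\ge\min\{ps_2,\ s_2+\delta_1/p\}$. By 3.1, either $1-\delta_2\le(1-\delta_1)/p$ or $\delta_2\ge(2-1/p)\delta_1$. ∎

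**Corollary 3.3.** *Let $E/F$ be cyclic of degree $p^m$, and let $E_j$ be its subextension of degree $p^j$.*

1. *There is an index $j_0$ with $\delta(E_{j_0}/F)\le3/2$ and $\delta(E/E_{j_0})\ge m-j_0-1$.*
2. *If $m\ge4$ and $\delta(E/E_{m-4})\le2$, then $\delta(E/F)\le5$ and $\delta(E_1/F)\le(2/3)^{m-4}$.*
3. *If $\delta(E/F)\le1/2$, then $\delta(E_1/F)\le(2/3)^{m-1}\delta(E/F)$.*

*Proof.* The numbers $\delta_j=\delta(E_j/E_{j-1})\in[0,1]$ are non-decreasing by 3.2. Let $j_0$ be the number of those that are at most $1/2$. Then $\delta_j\le\frac23\delta_{j+1}$ for $j<j_0$, and $1-\delta_j\le2^{j_0-j}$ for $j>j_0$. This gives (1). In (2) we have $j_0\ge m-3$, and in (3) we have $j_0=m$. ∎

**Lemma 3.4.** *Let $\psi:G_F\to\mathbb Z/p^m$ be a continuous surjective character, cutting out the extension $E/F$. Suppose that some $x\in\mathbf C$ satisfies $gx-x\equiv\psi(g)\bmod p^m$ for all $g\in G_F$. Then $\delta(E/F)\le2$.*

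*Proof.* By Ax's theorem, $x\equiv x'\bmod p^{m-2}$ with $x'\in E$. If $\psi(\sigma)=1$, then $\sigma x'-x'-1$ has valuation at least $m-2$ and trace $-p^m$. ∎

## 4. Differentials and the Construction of Sen Operators

**4.1.** Put $\Omega=\Omega^1_{\mathcal O/\mathbb Z_p}$, a $p$-divisible module, and $\Omega_F=\Omega^1_{\mathcal O_F/\mathbb Z_p}$. We use two known facts.

- (D1) The map $\mathcal O\otimes_{\mathcal O_F}\Omega_F\to\Omega$ is injective [GR, 6.3.32]. We regard $\Omega_F$ as a subset of $\Omega$.
- (D2) Every element of $\Omega$ killed by $p^{n-1}$ lies in $\mathcal O\,\mathrm d\log\zeta_{p^n}$, and the annihilator of $\mathrm d\log\zeta_{p^n}$ is contained in $p^{n-1}\mathcal O$.

For $\overline{\mathbb Z}_p$, (D2) is Fontaine's theorem [Fo, Théorème 1']. The general case follows because $\mathcal O\otimes\Omega^1_{\overline{\mathbb Z}_p/\mathbb Z_p}\to\Omega$ is injective with torsion-free cokernel [GR, 6.5.8, 6.5.20].

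**4.2.** For $0\ne x\in\mathcal O$, choose $y$ with $y^{p^m}=x$ and $v(y)\le m$, and put $\mathrm d\log x=(p^m/y)\,\mathrm dy$. This does not depend on $(m,y)$, and it satisfies $x\,\mathrm d\log x=\mathrm dx$. It extends to an equivariant homomorphism $\overline K^\times\to\Omega$.

Suppose that $x=\sum x_j$ with $x,x_j\in\overline K^\times$, and that $a$ and all the $ax_j/x$ lie in $\mathcal O$. Differentiating $a=\sum ax_j/x$ gives
$$a\,\mathrm d\log x=\sum_j(ax_j/x)\,\mathrm d\log x_j.\tag{4.2.1}$$

Let $\omega_F\subseteq\Omega$ be the $\mathcal O$-module generated by $\mathrm d\log F^\times$. The group $F^\times$ is generated by elements with valuation in $[0,1]$. Hence $p\,\mathrm d\log F^\times\subseteq\Omega_F$, and
$$p\,\omega_F\subseteq\mathcal O\Omega_F\subseteq\omega_F.$$
If $E/F$ is finite, then $\omega_E/\omega_F$ is killed by a power of $p$. Indeed, if $x\in\mathcal O_E$ is a primitive element with minimal polynomial $f$, then $f'(x)\mathcal O_E\subseteq\mathcal O_F[x]$ and $f'(x)\,\mathrm dx\in\mathcal O\Omega_F$.

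We write $\mathrm{lg}$ for the normalized length of $\mathcal O$-modules [NR]. It is additive in exact sequences, it equals the supremum of its values on finitely generated submodules, and $\mathrm{lg}(\mathcal O/a)=v(a)$.

**Lemma 4.3.** *Let $\mu_p\subseteq F$, and let $E/F$ be a finite Galois $p$-extension. Then $\mathrm{lg}(\omega_E/\omega_F)\le\delta(E/F)$. In particular, $\omega_E/\omega_F$ is killed by every element of valuation greater than $\delta(E/F)$.*

*Proof.* By additivity we may assume that $[E:F]=p$. With the notation of 3.1, choose $x$ with $v(\sigma x/x-1)=i+\varepsilon$, where $\varepsilon\ge0$ is small. Let $f$ be its minimal polynomial.

The basis dual to $(x^j)_{0\le j<p}$ for the trace form is $(b_j/f'(x))$, where $f(T)/(T-x)=\sum b_jT^j$. We have $v(b_j)\ge(p-1-j)v(x)$. Hence in any expansion $z=\sum z_jx^j$ with $z_j\in F$, we have $v(z_jx^j)\ge v(z)-(p-1)\varepsilon$. By (4.2.1),
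$$a\,\omega_E\subseteq\omega_F+\mathcal O\,\mathrm d\log x\qquad\text{whenever }v(a)\ge(p-1)\varepsilon.$$
Applying (4.2.1) to the expansion of $x^p$ gives $x^{1-p}f'(x)\,\mathrm d\log x\in\omega_F$. This coefficient has valuation $\delta+(p-1)\varepsilon$.

Therefore a submodule of $\omega_E/\omega_F$ with $q$ generators has length at most $q\,v(a)+\delta+(p-1)\varepsilon$. Let $\varepsilon$ and $v(a)$ tend to $0$. ∎

**Lemma 4.4.** *Let $m\geq1$, $\mu_{p^m}\subseteq F$, and $E=F(y_1,\dots,y_q)$ with $y_j^{p^m}\in F^\times$. Then $p^{m+3q}\omega_E\subseteq\omega_F$.*

*Proof.* We show that $p^{3q}\omega_E\subseteq\omega_F+\sum_j\mathcal O\,\mathrm d\log y_j$. By induction we may take $E=F(y)$. Let $E'=E_{j_0}$ be as in 3.3.(1), and put $N=[E:E']$. Then $p^2\omega_{E'}\subseteq\omega_F$ by 4.3.

Any $z\in E$ equals $\sum_{0\le j<N}z_jy^j$, where $z_j=N^{-1}\mathrm{Tr}_{E/E'}(zy^{-j})$. Thus $v(z_jy^j)\ge v(z)-1$, and (4.2.1) gives $p\,\omega_E\subseteq\omega_{E'}+\mathcal O\,\mathrm d\log y$. ∎

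**4.5.** By 4.2, $\mathscr E_K$ is the space of sequences $\alpha=(\alpha_k)_{k\ge0}$ in the torsion module $\Omega/\omega_K$ with $p\alpha_{k+1}=\alpha_k$. It does not change under finite extensions of $K$. Put $[\alpha]=\alpha_0$, so that $\alpha_k=[p^{-k}\alpha]$. The map $[\ ]:\mathscr E_K\to\Omega/\omega_K$ is surjective. Its kernel $\mathscr E_K^+$ is a $p$-adically separated $\mathcal O_{\mathbf C}$-lattice, so it defines a norm on $\mathscr E_K$.

Let $\rho:G_K\to\mathcal G$ be as in 2.2, and put $F_n=L_n(\mu_{p^n})$ for $n\ge2$. If $n<m\le2n$, then $\mathrm{Gal}(F_m/F_n)$ embeds in $(\mathbb Z/p^{m-n})^{d+1}$. So $p^{m-n+3(d+1)}\omega_{F_m}\subseteq\omega_{F_n}$ by 4.4. An arbitrary interval $[n,m]$ can be cut into at most $1+\log_2(m/n)$ intervals of this kind. Hence there is a constant $c$ such that, for all $m\ge n\ge2$,
$$p^k\omega_{F_m}\subseteq\omega_{F_n}\ \text{ if }k\ge\tfrac32(m-n)+c,\qquad p^k\omega_{F_m}\subseteq\omega_K\ \text{ if }k\ge\tfrac32m+c.\tag{4.5.1}$$

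Let $\lambda\in\Lambda^*=\mathrm{Hom}(\Lambda,\mathbb Z_p)$. By 2.2, the map $g\mapsto\zeta_{p^{2n}}^{\lambda(g)}$ is a character $G_{F_n}\to\mu_{p^n}$. By Hilbert 90 there is $y_n=y_n(\lambda)\in\overline K^\times$, unique up to $F_n^\times$, such that
$$g(y_n)=\zeta_{p^{2n}}^{\lambda(g)}y_n\quad\text{for all }g\in G_{F_n}.$$
Note that $y_n^{p^n}\in F_n$ and $y_{n+1}^{p^2}/y_n\in F_{n+1}$.

**Proposition 4.6.** *There is a unique $\theta(\lambda)\in\mathscr E_K$ such that, for some $c$ and all $n\ge2$,*
$$p^c\big([p^{-2n}\theta(\lambda)]-\mathrm d\log y_n\big)\in\omega_{F_n}/\omega_K.\tag{4.6.1}$$
*The map $\lambda\mapsto\theta(\lambda)\otimes\zeta^{-1}$ extends to a $G_K$-equivariant $\mathbf C$-linear map $\theta_\rho:\mathbf C\otimes\mathfrak g^*\to\mathscr E_K(-1)$, independent of $\zeta$ and $\mathcal G_0$. It is compatible with arbitrary extensions of complete valuation fields and with homomorphisms of $p$-adic analytic groups.*

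*Proof.* We have
$$p^{2m+2-k}\,\mathrm d\log y_{m+1}-p^{2m-k}\,\mathrm d\log y_m\in p^{2m-k}\omega_{F_{m+1}}.$$
By (4.5.1), the class of $p^{2m-k}\,\mathrm d\log y_m$ modulo $\omega_K$ is therefore constant for $m\gg k$. We take it as $\theta(\lambda)_k$. For $k=2n$ and $m\ge n$, the displayed differences lie in $p^{2(m-n)}\omega_{F_{m+1}}$. By (4.5.1), a fixed power of $p$ carries all of them into $\omega_{F_n}$. This proves (4.6.1).

The difference $\alpha$ of two solutions satisfies $[p^{c-\lfloor n/2\rfloor}\alpha]=0$ for all $n$, again by (4.5.1). Thus $\alpha=0$. Uniqueness gives $\mathbb Z_p$-linearity and independence of $\zeta$. It also gives equivariance, because for $h\in G_K$ the element $h(y_n(\lambda))$ is a valid choice of $y_n$ for $\chi(h)\,\lambda\circ\mathrm{Ad}(\rho(h))^{-1}$.

Finally, let $K'/K$ be an extension of complete valuation fields. Let $\rho':G_{K'}\to\mathcal G'$ and $f:\mathcal G'\to\mathcal G$ satisfy $f\rho'=\rho|_{G_{K'}}$. Choose $\mathcal G_0'$ with $f(\mathcal G'_0)\subseteq\mathcal G_0$. Then $F_n\subseteq F_n'$, and $y_n(\lambda)$ is a valid choice of $y_n(f^*\lambda)$. So $\theta_{\rho'}(f^*\lambda)$ is the image of $\theta_\rho(\lambda)$. The case $f=\mathrm{id}$ shows independence of $\mathcal G_0$. ∎

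We often drop the twist by $\zeta^{-1}$. Multiplying (4.6.1) by $p^n$, we get
$$[p^{c-n}\theta(\lambda)]\in\omega_{F_n}/\omega_K\qquad\text{for all }\lambda\in\mathcal O_{\mathbf C}\otimes\Lambda^*.\tag{4.6.2}$$

**Example 4.7.** Let $t\in K^\times$ have compatible roots $t_{p^n}$, and define $\xi$ by $g(t_{p^n})=\zeta_{p^n}^{\xi(g)}t_{p^n}$. Take $\rho=\left(\begin{smallmatrix}\chi&\xi\\0&1\end{smallmatrix}\right)$, and let $\mathcal G_0$ consist of the matrices of this shape congruent to $1$ modulo $p^2$. Then $\log g\equiv g-1\bmod p^{2n}$ on $\mathcal G_n$. So we may take $y_n(\mathrm d\chi)=\zeta_{p^{2n}}$ and $y_n(\mathrm d\xi)=t_{p^{2n}}$. Hence
$$\theta(\mathrm d\chi)=(\mathrm d\log\zeta_{p^n})_n\otimes\zeta^{-1},\qquad\theta(\mathrm d\xi)=(\mathrm d\log t_{p^n})_n\otimes\zeta^{-1}.$$

**4.8.** Fix a basis $e_1,\dots,e_d$ of $\Lambda$. A subspace of codimension $r$ in $\mathbf C\otimes\mathfrak g^*$ has, after reordering the $e_i$, an *echelon basis*
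$$\lambda_j=e_j^*+\sum_{i\le r}a_{ij}e_i^*\qquad(r<j\le d),\quad a_{ij}\in\mathcal O_{\mathbf C}.\tag{4.8.1}$$
To find it, choose a Plücker coordinate of least valuation.

The subspace $\ker\theta$ is $G_K$-stable, and $\mathcal G_n$ acts trivially on $\Lambda^*/p^n$. Hence its echelon basis satisfies
$$g(a_{ij})\equiv a_{ij}\bmod p^n\qquad\text{for all }g\in G_{L_n}.\tag{4.8.2}$$
In particular $a_{ij}\in\widehat L$.

**Proposition 4.9.** *Let $\lambda=\sum a_ie_i^*\in\ker\theta$ have coefficients in $\mathcal O_{\mathbf C}$ satisfying* (4.8.2). *Then for every $n\ge2$ there is $x_n\in\overline K$ with*
$$gx_n-x_n\equiv\lambda(g)\bmod p^{2n-c}\qquad\text{for all }g\in G_{F_n}.$$

*Proof.* We may assume that $n$ is large. Write $F=F_n$. By Ax's theorem, choose $a_i'\in\mathcal O_F$ with $a_i'\equiv a_i\bmod p^{n-2}$. Put $\lambda'=\sum a_i'e_i^*$ and $\alpha=\sum a_i'\,\mathrm d\log y_n(e_i^*)\in\Omega$. For $g\in G_F$ we have
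$$g\alpha-\alpha=p^{-n}\lambda'(g)\,\mathrm d\log\zeta_{p^n}.$$

Since $\theta(\lambda')=\theta(\lambda'-\lambda)$ and $\lambda'-\lambda\in p^{n-2}\mathcal O_{\mathbf C}\otimes\Lambda^*$, the relations (4.6.1) and (4.6.2) give $p^c\alpha\in\omega_F$. So $p^b\alpha\in\mathcal O\Omega_F$ for an integer $b\ge2$ independent of $n$.

On the other hand $p^{n+1}\alpha\in\Omega_F$, because $y_n(e_i^*)^{p^n}\in F$. By (D1) and the faithful flatness of $\mathcal O_F\to\mathcal O$, we can write $p^{n+1}\alpha=p^{n+1-b}\beta$ with $\beta\in\Omega_F$. By (D2), $p^b\alpha-\beta=z\,\mathrm d\log\zeta_{p^n}$ for some $z\in\mathcal O$.

Apply $g-1$ to this equality and use (D2) again. We get $gz-z\equiv p^{b-n}\lambda'(g)\bmod p^{n-1}$. Since $\lambda'(g)\equiv\lambda(g)\bmod p^{2n-2}$, we can take $x_n=p^{n-b}z$. ∎

## 5. Growth of the Depth in a $p$-adic Analytic Extension

**5.1.** None of the assertions of 1.3 changes if we replace $(K,L)$ by $(K',LK')$ with $K'/K$ finite. For (2) this follows from 2.2 and 2.3. For (3), expand a vector of $\widehat{LK'}$ in an $\widehat L$-basis contained in $K'$. For (1) and (4), see 6.2 and 6.4.

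We may therefore assume that $\mu_{2p}\subseteq K$, that $\mathcal G=\mathrm{Gal}(L/K)$ equals $\mathcal G_0$, and that we are in one of two cases.

- (A) $\mu_{p^\infty}\subseteq L$. Then $F_n=L_n$.
- (B) $K_\infty=K(\mu_{p^\infty})$ is a $\mathbb Z_p$-extension of $K$, linearly disjoint from $L$.

In case (B), let $K_n$ be the subextension of $K_\infty/K$ of degree $p^n$. Put $M=LK_\infty$ and $M_n=L_nK_n$, and let $\gamma$ be a topological generator of $\mathrm{Gal}(M/L)$. The extension $M/K$, with its tower $(M_n)$, is of type (A).

We say that $\lambda\in\mathbf C\otimes\mathfrak g^*$ is *exact to order $k$ at level $n$* if there is $x\in\mathbf C$ with $gx-x\equiv\lambda(g)\bmod p^{n+k}$ for all $g\in G_{L_n}$.

**Proposition 5.2.** *Put $\eta=1/(d+3)$. Each member $\lambda$ of the echelon basis of $\ker\theta$ is exact to order $\eta n$ at every sufficiently large level $n$.*

*Proof.* Case (A) is 4.9. In case (B), apply 4.9 to $M$. The difference $x_{n+1}-x_n$ is invariant under $G_{M_{n+1}}$ modulo $p^{2n-c}$. By Ax's theorem we can successively modify $x_{n+1}$ by elements of $M_{n+1}$ so that $x_{n+1}\equiv x_n\bmod p^{2n-c}$. The limit $x$ satisfies
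$$gx-x\equiv\lambda(g)\bmod p^{2n-c}\qquad\text{for all }n\text{ and all }g\in G_{M_n}.$$
In particular $x\in\widehat M$. It remains to correct $x$ so that it is nearly invariant under $\gamma$.

Put $z=\gamma x-x$. Since $\gamma$ is central and fixes $\lambda(g)\in\widehat L$, the element $z$ is invariant under $G_{M_n}$ modulo $p^{2n-c}$. Choose $z_n\in M_n$ with $z_n\equiv z\bmod p^{2n-c}$. The operator $S_n=\sum_{0\le i<p^n}\gamma^i$ induces $\mathrm{Tr}_{M_n/L_n}$ on $M_n$. As $S_nz=\gamma^{p^n}x-x$, we have $v(S_nz_n)\ge2n-c$.

Put $\delta_n=\delta(M_n/L_n)\le n$, $k=\lfloor n/(d+2)\rfloor$ and $N=n+k$. Additivity gives $\delta_N\ge\delta_n-dk$. From the identity $p^kS_nz_n=S_Nz_N-S_N(z_N-z_n)$ we deduce
$$v(S_nz_n)\ge\min\{2n+k,\ 2n+\delta_N-k\}-c\ge\delta_n+n+k-c.$$
By 2.3.(a) there is $z_n'\in M_n$ with $S_nz_n'=S_nz_n$ and $v(z'_n)\ge n+k-c$. By the additive Hilbert 90, $z_n-z_n'=\gamma u-u$ for some $u\in M_n$.

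Now $x-u$ is invariant modulo $p^{n+k-c}$ under $\gamma$, hence under $\gamma^{\mathbb Z_p}$. On $\mathcal G_n\times\{1\}$ it has the same coboundary as $x$. So $\lambda$ is exact to order $k-c$ at level $n$. ∎

**Proposition 5.3.** *Let $\lambda_{r'+1},\dots,\lambda_d$ be an echelon basis of a subspace of codimension $r'$. Assume that its members are exact to order $k(l)\in\mathbb N$ at each level $l$. For $1\le l\le m\le2l$, let $L_{m,l}$ be the fixed field of the group*
$$\{g\in\mathcal G_l\mid e_i^*(g)\in p^m\mathbb Z_p\text{ for all }i\le r'\}.$$
*Then, for $l<m\le2l$,*
$$\delta(L_{m,l+1}/L_{m,l})\le d\,(2/3)^{h-4},\qquad\text{where }h=\min\{m-l,\ k(l)\}.\tag{5.3.1}$$
*Moreover $\delta(L_n/K)\le r'n+c+c\sum_{l<n}(2/3)^{k(l)}$.*

*Proof.* The bound (5.3.1) is trivial if $h\le4$, so assume $h>4$. For $j>r'$, the map $\psi_j(g)=p^{-l}e_j^*(g)$ is a surjective character $G_{L_{m,l}}\to\mathbb Z/p^h$. On this group we have $\lambda_j(g)\equiv e_j^*(g)\bmod p^m$. So $\psi_j$ satisfies the hypothesis of 3.4. By 3.3.(2), the extension cut out by $\psi_j\bmod p$ has depth at most $(2/3)^{h-4}$. The field $L_{m,l+1}$ is the compositum of these extensions, so (5.3.1) follows from 2.3.

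Now put $m_l=\min\{n,2l\}$. We pass from $L_{2,1}$ to $L_{n,n}=L_n$ through the inclusions
$$L_{m_l,l}\subseteq L_{m_l,l+1}\subseteq L_{m_{l+1},l+1}\qquad(1\le l<n).$$
The first inclusion is bounded by (5.3.1), with $h=\min\{n-l,\,l,\,k(l)\}$. The second has degree $p^{r'(m_{l+1}-m_l)}$, hence depth at most $r'(m_{l+1}-m_l)$. Summing over $l$ gives the result. ∎

**Theorem 5.4.** *We have $\delta(L_n/K)=rn+O(1)$. Moreover, $\Phi$ annihilates every locally analytic vector of $\widehat L$.*

*Proof.* The upper bound follows from 5.2 and 5.3.

*Lower bound in case* (A). The module $N=\sum_{i\le r}\mathcal O_{\mathbf C}\,\theta(e_i^*)$ is a lattice in $\mathrm{im}\,\theta$. All norms on a finite-dimensional $\mathbf C$-space are equivalent, so $\mathscr E_K^+\cap\mathrm{im}\,\theta\subseteq p^{-c}N$. Thus $[p^{c-n}N]$ has length at least $rn-O(1)$. It is contained in $\omega_{L_n}/\omega_K$ by (4.6.2), and we conclude by 4.3.

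*Lower bound in case* (B). We have $\delta(L_n/K)=\delta(M_n/K)-\delta(M_n/L_n)$. The map $\theta_M$ attached to $M$ has rank $r$ or $r+1$. If the rank is $r+1$, we conclude from case (A) and $\delta(M_n/L_n)\le n$.

If the rank is $r$, it suffices to bound $\delta(M_n/L_n)$. In this case some member $\lambda$ of the echelon basis of $\ker\theta_M$ has $a=\lambda(\gamma)\ne0$. Take $n$ large, and put $m=\lceil2n/3\rceil$ and $k=n-m-\lceil v(a)\rceil$. By (4.8.2), choose $a'\in M_m$ with $a'\equiv a\bmod p^{m-2}$. Let $x_m$ be given by 4.9 for $M$. If $g\in G_{L_nK_m}$ acts on $K_\infty$ as $\gamma^{p^mt}$, then
$$gx_m-x_m\equiv\lambda(g)\equiv a'p^mt\bmod p^n.$$
Lemma 3.4, applied to $x_m/(a'p^m)$, gives $\delta(L_nK_{m+k}/L_nK_m)\le2$. Then $\delta(L_nK_{m+k}/L_n)\le5$ by 3.3.(2). Hence $\delta(M_n/L_n)\le5+\lceil v(a)\rceil$.

*Locally analytic vectors.* Let $\mathfrak D$ be the set of $\lambda\in\widehat L\otimes\mathfrak g^*$ which, for each $k$, are exact to order $k$ at all large levels. This is an $\widehat L$-subspace, because scalars can be approximated by elements of $L_n$. It contains the echelon basis of $\ker\theta$ by 5.2. It also contains the differential at $1$ of the orbit map of any locally analytic vector.

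Let $r'\le r$ be the codimension of $\mathfrak D$. Applying 5.3 to its echelon basis gives $\delta(L_n/K)\le r'n+o(n)$. The lower bound forces $r'=r$, so $\mathfrak D\subseteq\ker\theta$. ∎

## 6. Lie Algebras of Wild Groups and Perfectoidness

**Lemma 6.1.** *Let $F/K$ be finite, and let $E/F$ be finite Galois. Let $P$ be the normal subgroup of those $\sigma\in\mathrm{Gal}(E/F)$ with $\inf_{x\in E^\times}v(\sigma x/x-1)>0$. Then $E^P$ is the largest Galois subextension of $E/F$ of depth $0$.*

*Proof.* Let $E'/F$ be a Galois subextension on which $P$ acts non-trivially. Let $\tau$ be an element of prime order $\ell$ in the image of $P$ in $\mathrm{Gal}(E'/F)$. The operator $\mathrm{Tr}_{E'/E'^\tau}-\ell=\sum_j(\tau^j-1)$ raises valuations by a fixed positive amount. If $\ell\ne p$, the trace would be injective, which is absurd. So $\ell=p$ and $\delta(E'/F)>0$.

It remains to prove that $\delta(E/F)\le\delta(E/E^P)$. Say that a function $f:\mathrm{Gal}(E/F)\to E$ has *size* at most $t$ if $f(\sigma)=\sum_ka_k\sigma(b_k)$ for some $a_k,b_k\in E$ with $v(a_kb_k)\ge-t$. These bounds add under multiplication of functions.

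Fix $\varepsilon>0$. By [BGR, 2.6.2], there is a basis $(a_k)$ of $E/E^P$ whose dual basis $(b_k)$ satisfies $v(a_k\mathrm{Tr}_{E/E^P}(b_kx))\ge v(x)-\varepsilon$ for all $x\in E$. The function $\sigma\mapsto\sum a_k\sigma(b_k)$ then has size at most $\delta(E/E^P)+\varepsilon$. On $P$ it is the characteristic function of $\{1\}$.

For each $\tau\notin P$, choose $x$ with $v(\tau x/x-1)\le\varepsilon$. The function $\sigma\mapsto(\sigma x-\tau x)/(x-\tau x)$ has size at most $\varepsilon$. It takes the value $1$ at $1$ and the value $0$ at $\tau$.

The product of all these functions is the characteristic function of $\{1\}$ on $\mathrm{Gal}(E/F)$. It has size at most $t=\delta(E/E^P)+[E:F]\varepsilon$. Summing its values gives a relation $\sum a'_k\mathrm{Tr}_{E/F}(b'_k)=1$ with $v(a'_kb'_k)\ge-t$. Hence $\delta(E/F)\le t$. ∎

**6.2.** By 6.1, the groups $P$ surject onto each other as $E$ varies. So the image of $P_F$ in $\mathrm{Gal}(E/F)$ is $P$, and it is trivial if and only if $\delta(E/F)=0$. By definition, $P_F=P_K\cap G_F$.

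Suppose that $K$ is defectless. Then every finite extension has an orthogonal basis, and the infimum in 6.1 is attained on that basis. So $P_K$ is the wild inertia group. Its index in the inertia group is prime to $p$, so the two images in $\mathcal G$ have the same Lie algebra.

**Theorem 6.3.** *The rational hull of $\Phi$ is $\mathrm{Lie}(\rho(P_K))$.*

*Proof.* We first show that $\theta=0$ if and only if $\rho(P_K)$ is finite. We make the reductions of 5.1. By 5.4, $\theta=0$ means that $\delta(L_n/K)$ is bounded. Put $\epsilon_n=\sup_m\delta(L_m/L_n)$. By 6.2, $\rho(P_K)$ is finite if and only if $\epsilon_n=0$ for large $n$. So we must show that $\epsilon_n\to0$ implies $\epsilon_n=0$ for large $n$.

Suppose that $\epsilon_n\le1/2$. The extension $L_{2n}/L_n$ is the compositum of $d$ cyclic extensions of degree $p^n$, whose first layers generate $L_{n+1}$. By 3.3.(3),
$$\epsilon_n-\epsilon_{n+1}=\delta(L_{n+1}/L_n)\le d\,(2/3)^{n-1}\epsilon_n.$$
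Summing gives $\epsilon_n\le\epsilon_n\sum_{m\ge n}d\,(2/3)^{m-1}$. Hence $\epsilon_n=0$ for large $n$.

Now let $S\subseteq\mathfrak g$ be $\mathrm{Ad}(\mathcal G)$-stable, and apply this equivalence to $G_K\to\mathcal G/N_S$. It shows that $\Phi\subseteq\mathbf C\otimes S$ if and only if $\mathrm{Lie}(\rho(P_K))\subseteq S$. Both the rational hull of $\Phi$ and $\mathrm{Lie}(\rho(P_K))$ are $\mathrm{Ad}(\mathcal G)$-stable, so they are equal. ∎

**Theorem 6.4.** *The field $\widehat L$ is perfectoid if and only if $\theta$ is surjective.*

*Proof.* By [GR, 6.6.2, 6.6.12], $\widehat L$ is perfectoid if and only if $\Omega^1_{\mathcal O/\mathcal O_L}=0$, and then every finite extension of $L$ has depth $0$. Since $\Omega$ is $p$-divisible, the condition amounts to $p^c\Omega\subseteq\omega_L$ for some $c$. By 4.2 it is insensitive to finite extensions, so we make the reductions of 5.1.

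Suppose that $\theta$ is surjective. By (4.6.2), $\Omega=\bigcup_n\omega_{F_n}$. The map attached to $L(\mu_{p^\infty})$ has the same rank as $\theta$. So $\delta(F_n/L_n)$ is bounded by 5.4, and 4.3 gives $p^c\Omega\subseteq\omega_L$.

Conversely, suppose that $\widehat L$ is perfectoid. Put $t_n=\zeta_{p^n}$. We claim that $(\mathrm d\log t_n)_n\in\mathrm{im}\,\theta$. Otherwise the map attached to $\bigcup_nL(t_n)$ has rank $r+1$, by 4.7. Then 5.4 gives $\delta(L_n(t_n)/L_n)\ge n-c$, and so
$$\delta(L_n(t_m)/L_n)\ge m-c\qquad\text{for all }n\ge m\ge1.$$
For fixed $m$, the left side tends to $\delta(L(t_m)/L)=0$ as $n\to\infty$. This is a contradiction when $m>c$.

We may thus replace $L$ by $L(\mu_{p^\infty})$ without changing $\mathrm{im}\,\theta$. The same argument then applies to compatible $p^n$-th roots $t_n$ of any $t\in K^\times$.

Let $\alpha\in\Omega$, and write $p^k\alpha=\sum a_i\,\mathrm d\log s_i$ with $s_i\in K^\times$. Then $\alpha-\sum a_i\,\mathrm d\log s_i^{1/p^k}$ is torsion. By (D2), it follows that $[\mathrm{im}\,\theta]=\Omega/\omega_K$. So $\mathscr E_K=\mathrm{im}\,\theta+p^k\mathscr E_K^+$ for all $k$. A finite-dimensional subspace is closed, so $\theta$ is surjective. ∎

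## 7. Construction of Locally Analytic Vectors

We keep the reductions of 5.1, and the echelon basis (4.8.1) of $\ker\theta$.

**Lemma 7.1.** *There is a constant $c_0\in\mathbb N$ with the following property. Let $n\geq1$, and let $f:G_{L_n}\to\mathbf C$ be a map which, modulo $p^A$, is a $1$-cocycle vanishing on $G_{L_{2n}}$. Then there is $b\in\mathbf C$ with $f(g)\equiv gb-b\bmod p^{A-n-c_0}$ for all $g\in G_{L_n}$.*

*Proof.* Put $F=L_{2n,n}$, so that $\mathrm{Gal}(F/L_n)\cong(\mathbb Z/p^n)^r$. By 5.2 and (5.3.1) we have $\delta(L_{2n}/F)\le c$. Hence $\delta(F/L_n)\ge rn-c$ by 5.4.

Each of the following reductions decreases $A$ by a bounded amount. By Ax's theorem, we may regard $f$ as a map $\mathrm{Gal}(L_{2n}/L_n)\to L_{2n}$. Choose $w\in L_{2n}$ with $\mathrm{Tr}_{L_{2n}/F}(w)=1$ and $v(w)\ge-c$. After adding the coboundary of $\sum_{h\in\mathrm{Gal}(L_{2n}/F)}h(w)f(h)$, we may assume that $f$ vanishes on $G_F$ modulo $p^A$. By Ax's theorem again, we may regard $f$ as a map $\mathrm{Gal}(F/L_n)\to F$.

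Let $\sigma_1,\dots,\sigma_r$ be a basis of this group. Define operators on $F$ by
$$R_i=p^{-n}\sum_{0\le k<p^n}\sigma_i^k,\qquad Q_i=p^{-n}\sum_{0\le k<p^n}k\,\sigma_i^k,\qquad\Pi_i=R_1\cdots R_i.$$
Then $(\sigma_i-1)Q_i=1-R_i$. Each $\Pi_i$ is a normalized trace onto a subfield. Since $v([E':E])-\delta(E'/E)$ is non-negative and additive in towers, $\Pi_i$ lowers valuations by at most $c$.

Put $b=\sum_i\Pi_{i-1}Q_if(\sigma_i)$. Modulo $p^A$ we have $(\sigma_j-1)f(\sigma_i)\equiv(\sigma_i-1)f(\sigma_j)$ and $p^nR_jf(\sigma_j)\equiv0$. As $\Pi_r=\Pi_rR_j$, we get
$$(\sigma_j-1)b\equiv(1-\Pi_r)f(\sigma_j)\equiv f(\sigma_j)\bmod p^{A-n-c}.$$
A cocycle vanishing on generators is zero, so this proves the lemma. ∎

**7.2.** Write $\mathbf a=(a_{ij})$. The space $\Phi$ has the basis $\phi_i=e_i-\sum_ja_{ij}e_j$ for $i\le r$. By equivariance, applying $g\in G_K$ to the coefficients carries $\Phi$ to $\mathrm{Ad}(\rho(g))^{-1}\Phi$. Hence $g(\mathbf a)$ is given by restricted power series over $\mathbb Z_p$ in $\mathbf a$ and $p^{-1}\log\rho(g)$, for $g\in G_{L_1}$.

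So the $a_{ij}$ are locally analytic vectors. The derivative of $\mathbf a$ along $\xi\in\mathbf C\otimes\mathfrak g$ is, up to sign, the matrix of $\mathrm{ad}(\xi):\Phi\to(\mathbf C\otimes\mathfrak g)/\Phi$. This derivative vanishes for $\xi\in\Phi$, by 5.4. Thus $\Phi$ is a Lie subalgebra.

Let $\mathbb G$ be the polydisc $\mathcal O_{\mathbf C}\otimes p\Lambda$ with the Baker–Campbell–Hausdorff group law $*$. It contains $\mathcal G_1$ and the subgroup $\mathbb H=\mathbb G\cap\Phi$. In the coordinates $z_i=e_i^*/p$, the group law is given by restricted power series over $\mathbb Z_p$, congruent to addition modulo $p$. Hence the map
$$(t,u)\longmapsto\Big(p\sum_{i\le r}t_i\phi_i\Big)*\Big(p\sum_{j>r}u_je_j\Big)$$
is an isomorphism of polydiscs, and the $u_j$ are restricted power series over $\mathbb Z_p$ in $\mathbf a$ and $z$. The ring $R=\mathcal O_{\mathbf C}\langle u_{r+1},\dots,u_d\rangle$ consists of the elements of $\mathcal O_{\mathbf C}\langle z\rangle$ that are invariant under left translation by $\mathbb H$.

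We let $g\in G_{L_1}$ act on $\mathcal O_{\mathbf C}\langle z\rangle$ by
$$(g\cdot f)(z)={}^gf(\rho(g)^{-1}*z),$$
where ${}^gf$ is obtained by applying $g$ to the coefficients. This action preserves $R$. If $f\in R$ is invariant under $G_{L_n}$, then $g(f(1))=f(\rho(g))$ for $g\in G_{L_n}$. So $f(1)$ is a locally analytic vector of $\widehat L$, whose orbit map near $1$ is $f$.

**Theorem 7.3.** *The space $\Phi$ is the annihilator of the locally analytic vectors of $\widehat L$.*

*Proof.* Call a tuple $u'\in R^{d-r}$ a *chart* if $u'\equiv u\bmod p$. Then $R=\mathcal O_{\mathbf C}\langle u'\rangle$, and the members of $u'$ have linearly independent differentials at $1$. By 5.4 and 7.2, it suffices to find a chart invariant under some $G_{L_n}$.

Say that a chart has *precision* $\nu\in\mathbb N$ at level $n$ if it is $G_{L_n}$-invariant modulo $p^\nu$. Let $\nu(n)\in\mathbb N\cup\{\infty\}$ be the supremum of these precisions.

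*Step 1. We have $\nu(n)\ge(1+\eta)n-c$.* The element $g\cdot u_j=u_j(g(\mathbf a),\rho(g)^{-1}*z)$ is a restricted power series over $\mathbb Z_p$ in $\mathbf a$, $z$ and $p^{-1}\log\rho(g)$. Its derivative at $g=1$ vanishes along $\Phi$, because $\Phi$ kills $\mathbf a$ and $u_j$ is $\mathbb H$-invariant. Let $w_{jk}\in p^{-1}R$ be its derivative along $e_k$. For $g\in G_{L_n}$ we obtain
$$g\cdot u_j\equiv u_j+\sum_{k>r}\lambda_k(g)w_{jk}\bmod p^{2n-2},\qquad g\cdot w_{jk}\equiv w_{jk}\bmod p^{n-2}.$$
For $n$ large, 5.2 gives $x_k\in\mathbf C$ with $gx_k-x_k\equiv\lambda_k(g)\bmod p^{(1+\eta)n}$ on $G_{L_n}$. By Ax's theorem we may assume $v(x_k)\ge n-2$. Then $(u_j-\sum_kx_kw_{jk})_j$ is a chart with the required precision.

*Step 2. Let $u'$ have precision $\nu\ge n+c_0+7$ at level $n$. Put $A=\nu+1+n+c_0$, and suppose that $\nu(2n)\ge A$. Then some chart congruent to $u'$ modulo $p^{\nu-4}$ has precision $\nu+1$ at level $n$.*

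Let $u''$ have precision $A$ at level $2n$, and write $u'=\psi(u'')$. The coefficients of $\psi$ are $G_{L_{2n}}$-invariant modulo $p^\nu$. By Ax's theorem, $\psi\equiv\psi'\bmod p^{\nu-2}$ for a tuple $\psi'$ of polynomials over $\mathcal O_{L_{2n}}$. The chart $w=\psi'(u'')$ is congruent to $u'$ modulo $p^{\nu-2}$, and has precision $A$ at level $2n$.

For $g\in G_{L_n}$, write $g\cdot w=w+f_g(w)$. Then $f_g\equiv0\bmod p^{\nu-2}$, so $f_{gh}\equiv f_g+{}^gf_h\bmod p^{2\nu-4}$. As $2\nu-4\ge A$, Lemma 7.1 applies to each coefficient of $f_g$. Modulo $p^A$, the series $f_g$ depends only on the class of $g$ in $\mathcal G_n/\mathcal G_{2n}$, so only finitely many coefficients are involved.

We obtain a tuple of polynomials $b$ with $f_g\equiv{}^gb-b\bmod p^{\nu+1}$. By Ax's theorem we may assume that $b\equiv0\bmod p^{\nu-4}$. Since $2\nu-6\ge\nu+1$, the chart $w-b(w)$ has precision $\nu+1$ at level $n$.

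*Step 3.* Let $n$ be large, and suppose that $\nu(n)$ is finite. Steps 1 and 2 give $\nu(2n)\le\nu(n)+n+c_0$. Iterating, we get $\nu(2^kn)\le\nu(n)+2^kn+kc_0$ for all $k$. This contradicts Step 1.

So $\nu(n)=\infty$ for all large $n$. We can then repeat Step 2 indefinitely at a fixed large level $n$. The resulting charts converge to a $G_{L_n}$-invariant chart. ∎

This completes the proof of Theorem 1.3.

## 8. Comparison and Application to $p$-adic Varieties

**Proposition 8.1.** *Let $t_1,\dots,t_q\in K^\times$ have compatible $p$-power roots, with cocycles $\xi_1,\dots,\xi_q$ as in* 4.7. *Put $\xi_0=\log\chi$ and $t_{0,p^n}=\zeta_{p^n}$. Put $T_i=(\mathrm d\log t_{i,p^n})_n\otimes\zeta^{-1}$, and let $\Gamma$ be the Galois group over $K$ of the field generated by all the $t_{i,p^n}$.*

*Let $(V,\rho)$ be a finite-dimensional $\mathbb Q_p$-representation of $G_K$. Assume that, in some basis of $\mathbf C\otimes V$, an open subgroup of $G_K$ acts by matrices $A(g)$, where $A$ is an analytic function on an open subgroup of $\Gamma$. Write its differential at $1$ as $\sum_iA_i\,\mathrm d\xi_i$, and let $\varphi_i$ be the endomorphism with matrix $A_i$ in this basis. Then*
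$$\theta_\rho(\lambda)=\sum_{i=0}^q\lambda(\varphi_i)\,T_i\qquad\text{for all }\lambda\in\mathrm{End}(V)^*.$$

*Proof.* Let $U$ be the matrix of the given basis in a basis of $V$. Then $g(U)=\rho(g)^{-1}UA(g)$. So, after a finite extension of $K$, the entries of $U$ are locally analytic vectors for $G_K\to\mathrm{GL}(V)\times\Gamma$. Their differentials form the matrix $-\mathrm d\rho\cdot U+\sum_iUA_i\,\mathrm d\xi_i$. By 5.4, $\theta$ kills every entry of this matrix. Since $\theta(\mathrm d\xi_i)=T_i$ by 4.7, the formula follows. ∎

**8.2.** Let $K$ be discretely valued, and let $t_1,\dots,t_q$ lift a $p$-basis of its residue field. Then $T_0,\dots,T_q$ form a basis of $\mathscr E_K(-1)$ [He1, 5.7].

The representation $\mathbf C\otimes V$ descends to a $K(\mu_{p^\infty})$-representation of $\Gamma$ [He1, 5.17, 5.18]. This descends further to a finite extension of $K$, since $\Gamma$ is topologically finitely generated. An open subgroup of $\Gamma$ then acts linearly and continuously, hence analytically. So 8.1 applies.

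He's Sen action is $f\mapsto\sum_if(T_i)\varphi_i$ [He1, 5.35]. It is therefore the transpose of $\theta_\rho$, and
$$\Phi^{\rm geo}(\mathbf C\otimes V)=\theta_\rho^{-1}(\mathbf CT_0)^\perp.\tag{8.2.1}$$

**8.3. Proof of Theorem 1.4.** (1) Put $k=K_{\rm can}$, and let $K'$ be the completion of $K\overline k$. Its inertia group is $I_K^{\rm geo}$.

We first check that $K'$ is defectless. Let $E/K$ be finite. By Epp's theorem [Ep], there is a finite extension $k_1/k$ such that $Ek_1/k_1$ has ramification index $1$. The same then holds for $Kk_1/k_1$. Any finite $k_2/k_1$ is an Eisenstein extension of an unramified extension. So this property persists over $k_2$, and the residue fields grow only by the residue field of $k_2$. In the limit, the degree of $E\overline k/K\overline k$ equals its residual degree. By Krasner's lemma, $K'$ is defectless.

After a finite extension of $K$, the same argument lets us assume that the residue field of $K'$ is separable algebraic over that of $K$. The $t_i$ then lift a $p$-basis for $K'$ as well. So the monomials in the $t_{i,p^n}$ ($1\le i\le q$) with exponents less than $p^n$ form an orthonormal basis of an extension of $K'$. This extension has depth $qn$.

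By 4.7 and 5.4, the images of $T_1,\dots,T_q$ in $\mathscr E_{K'}(-1)$ are linearly independent, while $T_0$ maps to $0$. By (8.2.1) and functoriality, $\Phi^{\rm geo}(\mathbf C\otimes V)$ is the space of Sen operators of $\rho|_{G_{K'}}$. We conclude by 1.3.(1).

(2), (3) The map $\widehat{\overline B}[1/p]\to\prod_{\mathfrak q}\widehat{\overline E}_{\mathfrak q}$ is injective [He1, 4.3]. After base change to $\widehat{\overline E}_{\mathfrak q}$, the Sen operators over $B$ generate those over $E_{\mathfrak p}$, compatibly with their geometric parts [He1, 11.4, 11.8].

So the rational hull of $\Phi^{\rm geo}(W)$ is the sum of the local rational hulls, and (2) follows from (1). For (3), a locally analytic vector maps in each $\widehat{\overline E}_{\mathfrak q}$ to a locally analytic vector for the decomposition group. That vector is killed by all the local Sen operators, by 5.4 and 8.2. ∎

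**8.4. Proof of Theorem 1.6.** Put $q=\dim X$, and let $V$ be a faithful representation of $\mathcal G$.

*Local description of $\theta_{\widetilde X}$.* We recall [RC, 2.4.4, 3.2.3, 3.2.4]; see also [QY, §2.2]. Take an affinoid open of $X$ with a toric chart $t_1,\dots,t_q$. After passing to a finite étale cover, let $Y_m$ be the cover obtained by extracting $p^m$-th roots of the $t_i$.

For $m$ large, the $\mathbb Z_p^q$-equivariant module $(\widehat{\mathcal O}\otimes V)(Y_\infty)$ descends to a finite projective $\mathcal O(Y_m)$-module $D$. An open subgroup of $\mathbb Z_p^q$ acts linearly and analytically on $D$, with derivatives $\varphi_1,\dots,\varphi_q$. Up to sign,
$$\theta_{\widetilde X}(\lambda)=\sum_i\lambda(\varphi_i)\,\mathrm d\log t_i\otimes\zeta^{-1}.$$

This has two consequences. First, by 8.1, $\theta_{\rho_{\tilde x}}$ is up to sign the fibre of $\theta_{\widetilde X}$ followed by the map $\mathrm d\log t_i\otimes\zeta^{-1}\mapsto T_i$.

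Second, the rank of $\theta_{\widetilde X}$ at a point is the rank of $(\varphi_i):\mathcal O(Y_m)^q\to\mathrm{End}(D)$ at any point above it. The covers used are finite and surjective, so the locus where this rank is less than a given integer is Zariski closed in $X$. An Abhyankar point lies on no Zariski closed subset of smaller dimension (see [Du, §1.4]). As $X$ is smooth and connected, the rank at $x$ is the maximal rank, and it is attained on a dense Zariski open subset.

*The field $\mathcal H(x)$.* Since $x$ is Abhyankar, there are units $s_1,\dots,s_q$ near $x$ such that $x$ induces a monomial valuation on $C(s_1,\dots,s_q)$. Let $K_0$ be the completion of this field. The fibre through $x$ of the map defined by $s_1,\dots,s_q$ has dimension $0$ (see [Du, §1.4]). So $\mathcal H(x)$ is finite over $K_0$. By the stability theorem [Te, 6.3.6], applied $q$ times, $K_0$ is defectless. Hence so is $\mathcal H(x)$.

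The extension $K_0(s_1^{1/p^n},\dots,s_q^{1/p^n})$ has an orthogonal basis of monomials, so its depth is $qn$. The union of these fields has perfectoid completion. By 4.7 and 1.3.(2),(4), the elements $S_j=(\mathrm d\log s_j^{1/p^n})_n\otimes\zeta^{-1}$ form a basis of $\mathscr E_{K_0}(-1)=\mathscr E_{\mathcal H(x)}(-1)$.

Apply the first consequence above to the Kummer torsor of $s_j$ near $x$. It shows that $S_j$ lies in the span of $T_1,\dots,T_q$. So the $T_i$ also form a basis. Thus $\theta_{\rho_{\tilde x}}$ is identified with the fibre of $\theta_{\widetilde X}$ at $\tilde x$.

*Conclusion.* Assertions (1) and (3) now follow from 1.3.(1) and 1.3.(4). For (2), put $S=\sum_g\mathrm{Ad}(g)\mathrm{Lie}(I_{\tilde x})$. By (1), $S$ is the sum of the rational hulls at the points above $x$. The geometric Sen morphism of the $\mathcal G/N_S$-torsor $\widetilde X/N_S$ therefore has rank $0$ at $x$. This is its maximal rank, so it vanishes everywhere. Hence $S$ contains the rational hull of every $\Phi^{\rm geo}_{\tilde y}$. ∎

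**8.5. Proof of Corollary 1.7.** The completed residue fields of a perfectoid space are perfectoid, and $X$ has Abhyankar points. So (1) follows from 1.6.(3).

For (2), let $x$ be the point of the geometric generic fibre defined by the generic point of the special fibre. The image of the representation is torsion-free. So by 1.6.(2), the geometric Sen operator vanishes if and only if $I_{\tilde x}$ is trivial.

Triviality of $I_{\tilde x}$ means that each finite layer of the tower, once defined over a large enough finite extension $k'/k$, is unramified at the generic point of the special fibre of $\mathcal X_{\mathcal O_{k'}}$. By Zariski–Nagata purity, this holds if and only if each layer extends to a finite étale cover of such a model. That is the required factorization. ∎
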